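\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{subsection}

\newtheorem{ithm}[subsection]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{para}[equation]{}

\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cM}{\breve{\mathcal{M}}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tW}{\widetilde{W}}

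\begin{document}
\title[Connected components of special cycles]{Connected components of special cycles on affine Deligne-Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on an unramified, Hodge-Newton irreducible Rapoport-Zink space, the locus where a given local order of endomorphisms acts meets each connected component in a non-empty connected set, provided that the order does not enlarge the residue field. This applies to non-maximal commutative orders, and to Kudla-Rapoport cycles in any signature. It follows from a theorem on closed affine Deligne-Lusztig varieties for all unramified groups, which we prove by unramified base change and Smith theory.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a finite field $k$ of characteristic $p$, and let $F$ be one of the fields $W(k)[1/p]$ and $k((t))$. We write $L$ for the completed maximal unramified extension of $F$, $\bar k$ for its residue field, $\epsilon$ for a uniformizer of $F$, and $\sigma$ for the Frobenius of $L/F$. Let $G$ be a reductive group scheme over $\cO_F$ with a Borel subgroup $B$ and a maximal torus $T\subset B$. Put $K=G(\cO_L)$, and let $I\subset K$ be the preimage of $B(\bar k)$. We regard $\Gr=G(L)/K$ and $\Fl=G(L)/I$ as increasing unions of perfections of projective $\bar k$-schemes \cite{Zhu}, \cite{BS}. The connected components $\Gr^c$ of $\Gr$ are the fibres of the Kottwitz map $w_G:\Gr\to\pi_1(G)$.

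An element $b\in G(L)$ defines an automorphism $\phi=b\sigma$ of $\Gr$ and of $\Fl$. For a dominant $\mu\in X_*(T)$ one has the closed affine Deligne-Lusztig variety
$$X_{\preceq\mu}(b)=\{x\in\Gr\mid \inv(x,\phi x)\preceq\mu\}.$$
It can only meet $\Gr^c$ if $c$ lies in the set
$$\Pi(\mu,b)=\{c\in\pi_1(G)\mid w_G(b)+\sigma(c)-c=[\mu]\}.$$
Let $\nu$ be the dominant Newton point of $b$, and $\bar\mu$ the $\sigma$-average of $\mu$. The pair $(\mu,b)$ is \emph{Hodge-Newton irreducible} if $\Pi(\mu,b)\neq\emptyset$ and every simple coroot has a strictly positive coefficient in $\bar\mu-\nu$. In this case $\pi_0(X_{\preceq\mu}(b))=\Pi(\mu,b)$. This is due to Viehmann \cite{Vi} for split groups, to Chen, Kisin and Viehmann \cite{CKV} for minuscule $\mu$, and to Nie \cite{Nie} in general. For other level structures see He and Zhou \cite{HZ}, and Gleason, Lim and Xu \cite{GLX}, who use \cite{GL}.

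These results say which $p$-divisible groups in an isogeny class can be joined by a chain of curves. We ask whether the chain can be chosen so that given endomorphisms persist along it. If the endomorphisms generate a maximal order, this is again a question about a Rapoport-Zink space. For other orders the stable lattices do not form a homogeneous space, and the arguments of the papers above do not apply. What survives is a convexity property, which we now formulate.

A \emph{line} in $\Fl$ is a set $\Lambda=\{y\mid\inv(z,y)\le s\}$, with $z\in\Fl$ and $s$ a simple affine reflection. It is a perfect projective line, and each $x\in\Fl$ has a unique nearest point $\pr_\Lambda(x)$ on it. We call a non-empty closed subset $\cC\subset\Fl$ \emph{linear} if the following conditions hold.
\begin{enumerate}
\item[(L1)] If $x\in\cC$ and $\inv(x,y)$ has length $0$, then $y\in\cC$.
\item[(L2)] If $x\in\cC$ and a line $\Lambda$ meets $\cC$, then $\pr_\Lambda(x)\in\cC$.
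\item[(L3)] A line which contains two points of $\cC$ is contained in $\cC$.
\end{enumerate}
Our main result is the following.

\begin{ithm}\label{main}
Suppose that $(\mu,b)$ is Hodge-Newton irreducible. Let $\cC\subset\Fl$ be linear with $\phi(\cC)=\cC$, and let $Z$ be its image in $\Gr$. Then for every $c\in\Pi(\mu,b)$ the set
$$X_{\preceq\mu}(b)\cap Z\cap\Gr^c$$
is non-empty and connected, and it has no higher \'etale cohomology with coefficients in $\Fp$. In particular $\pi_0(X_{\preceq\mu}(b)\cap Z)=\Pi(\mu,b)$.
\end{ithm}

The fixed points of a pro-$p$ group give one example (Corollary \ref{fixed}). The example which motivates the definition involves endomorphisms that need not come from $G$ at all, such as real multiplication on a polarized $p$-divisible group. Let $(G,b,\mu)$ be a simple unramified Rapoport-Zink datum of EL type, or of unitary or symplectic PEL type, as in \cite[\S5]{CKV}. Let $F_1/\Q_p$ be its unramified field of multiplication, $\mathbb X$ the corresponding $p$-divisible group, and $\cM$ the Rapoport-Zink space \cite{RZ}. By an \emph{order} we mean an $\cO_{F_1}$-subalgebra $R\subset\End^0_{F_1}(\mathbb X)$ which is finitely generated as a module, and which in the PEL case is stable under the Rosati involution. Let $\cM^R\subset\cM$ be the closed formal subscheme on which the elements of $R$ are endomorphisms.

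\begin{ithm}\label{orders}
Suppose that $(\mu,b)$ is Hodge-Newton irreducible, and that $R$ is a local order with the same residue field as $F_1$. Then $\cM^R$ meets each connected component of $\cM$ in a non-empty connected set.
\end{ithm}

Here $p$ is arbitrary, and $R$ need not be commutative or reduced. A commutative finite flat $\Z_p$-algebra is a product of local rings, each of which contains a unique unramified subring with the same residue field. So the moduli problem for any commutative order breaks up, according to its idempotents and the possible $\mu$, into spaces $\cM^R$ with $R$ as in the theorem. Some condition on $R$ is needed: for general orders, every projective scheme over $\Fp$ occurs up to perfection as an open and closed part of some $\cM^R$ (Example \ref{quiver}).

Now let $\cN$ be the supersingular Rapoport-Zink space of height $0$ for an unramified unitary group over $\Q_p$ of signature $(r,s)$, with $r,s>0$. Special homomorphisms $x_1,\dots,x_m$ define a Kudla-Rapoport cycle $\cZ(x_1,\dots,x_m)\subset\cN$, see \ref{krsetup}.

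\begin{ithm}\label{kr}
If the hermitian matrix $(x_i^\dagger x_j)$ is divisible by $p$, then $\cZ(x_1,\dots,x_m)$ is non-empty and connected.
\end{ithm}

This is the essential case, as a unimodular block of the matrix can be split off by passing to a smaller unitary group. In signature $(1,n-1)$ the connectedness of these cycles was conjectured in \cite{KR} and proved by Vandenbergen \cite{Va}, using the explicit stratification available in that signature.

We state the limits of the paper plainly. It extends the known description of connected components, and we claim nothing new for $Z=\Gr$. We treat only hyperspecial level and closed bounds. We do not reach the individual varieties $X_w(b)\subset\Fl$, nor the special cycles for orthogonal groups.

The proof has two steps. If $\bar\mu-\nu$ is large, we show that $X_{\preceq\mu}(b)\cap Z$ has the same cohomology modulo $p$ as the corresponding components of $Z$. In general $X_{\preceq\mu}(b)\cap Z$ is the fixed locus of a cyclic $p$-group on a space of periodic chains, which is governed by a power of $\phi$. Passing to this power makes $\bar\mu-\nu$ large, and Smith theory carries the result back.

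Several ingredients are borrowed. The link between Smith theory and cyclic base change is from Treumann and Venkatesh \cite{TV} and Feng \cite{Fe}. The convolution of constant $\Fp$-sheaves on Schubert varieties was studied by Cass \cite{Ca}, and Demazure powers by He and Nie \cite{HN2}. The reduction method is that of Deligne and Lusztig, in the affine form of \cite{GH} and \cite{He}. Conditions (L2) and (L3) abstract the usual proof that Springer fibres are connected, cf.\ \cite{KL}.

The paper is arranged as follows. In Section 2 we set up the cohomological formalism and show that spaces of chains in a linear set are acyclic. In Section 3 we show that most strata do not contribute to cohomology. Theorem \ref{main} is proved in Section 4, and Theorems \ref{orders} and \ref{kr} in Section 5.

\section{Linear subsets and their cohomology modulo $p$}

\subsection{Notation}

\begin{para}\label{coweights}
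Let $\alpha_l$, $l\in\Delta$, be the simple roots, and $\omega_l$ the fundamental weights in the rational span of the roots. Put $\rho=\sum\omega_l$, and let $2\rho^\vee$ be the sum of the positive coroots. For $\lambda\in X_*(T)_\Q$ we write $\lambda_l=\langle\omega_l,\lambda\rangle$, so that
$$\langle\alpha_l,\lambda\rangle=\sum_{m\in\Delta}\langle\alpha_l,\alpha_m^\vee\rangle\lambda_m.$$
For $\lambda,\mu\in X_*(T)$, the relation $\lambda\preceq\mu$ means that $[\lambda]=[\mu]$ in $\pi_1(G)$ and $\lambda_l\le\mu_l$ for all $l$. If $[\lambda]=[\mu]$, the \emph{meet} $\lambda\wedge\mu$ is the cocharacter in the same class with coordinates $\min(\lambda_l,\mu_l)$. A meet of dominant cocharacters is dominant, since the off-diagonal entries of the Cartan matrix are non-positive.
\end{para}

\begin{para}\label{weyl}
Let $W$ be the Weyl group, $w_0$ its longest element, and $\tW=X_*(T)\rtimes W$. We use $\inv$ for the relative position both on $\Fl$, with values in $\tW$, and on $\Gr$, with values in the dominant cocharacters. If $\Lambda$ is a line of type $s$ and $v=\inv(x,\pr_\Lambda(x))$, then $vs>v$, and $\inv(x,y)=vs$ for all other $y\in\Lambda$.

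The Demazure product on $\tW$ is defined by $\overline{IvI}\cdot\overline{IwI}=\overline{I(v*w)I}$. For $\lambda$ dominant let $w_\lambda$ be the longest element of $W\epsilon^\lambda W$. Then
$$\ell(w_\lambda)=\langle2\rho,\lambda\rangle+\ell(w_0),\qquad w_\lambda*w_\mu=w_{\lambda+\mu}.$$

For $n\ge1$ we have $\phi^n=b\sigma(b)\cdots\sigma^{n-1}(b)\sigma^n$. This is an operator of the same kind as $\phi$, for the unramified extension of $F$ of degree $n$. Its Newton point is $n\nu$.
\end{para}

\subsection{Negligible and acyclic sets}

\begin{para}\label{formalism}
Let $Y$ be a locally closed subset of a finite product of copies of $\Gr$ and $\Fl$. A subset of $Y$ is \emph{bounded} if it lies in a finite union of products of Schubert varieties. For an \'etale sheaf $\cF$ of $\Fp$-vector spaces we set
$$h(Y,\cF)=R\varprojlim_{Y'}R\Gamma_c(Y',\cF),\qquad h(Y)=h(Y,\Fp),$$
where $Y'$ runs over the bounded closed subsets of $Y$. We call $Y$ \emph{negligible} if $h(Y)=0$. We call a closed set $Y$ \emph{acyclic} if $\Fp\to h(Y)$ is an isomorphism. An acyclic set is non-empty and connected. By Artin-Schreier theory $\mathbb P^1$ is acyclic, and hence $\mathbb A^1$ is negligible.

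A closed subset $Y_1\subset Y$ gives an exact triangle $h(Y\setminus Y_1)\to h(Y)\to h(Y_1)$. If $f:Y\to Y_2$ is a morphism under which bounded sets have bounded preimages, then $h(Y)=h(Y_2,Rf_!\Fp)$. The complex $Rf_!\Fp$ is constructible on bounded sets, and its formation commutes with base change. So $Y$ is negligible if the fibres of $f$ over $\bar k$-points are negligible, and $h(Y_2)\cong h(Y)$ if $f$ is proper and these fibres are acyclic. We use these facts without comment.
\end{para}

\begin{lemma}[Smith theory]\label{smith}
Let a finite cyclic $p$-group act on the ambient product and preserve $Y$, and suppose that $Y$ has finite dimension. If $Y$ is negligible (resp.\ acyclic), then so is its fixed locus.
\end{lemma}

\begin{proof}
By induction we may assume that the group is generated by an element $g$ of order $p$. Exhaust $Y$ by $g$-stable bounded closed subsets. These are perfectly quasi-projective, so we can form their quotients. Let $\cA$ be the direct image of $\Fp$ on the quotient, and let $\cF$ be the constant sheaf on the image of $Y^g$. Put $\tau=1-g$. The stalks of $\cA$ are $\Fp$ at fixed points and $\Fp[\tau]/\tau^p$ elsewhere. Hence we have exact sequences
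\begin{gather*}
0\to\tau^{p-1}\cA\to\cA\to\tau\cA\oplus\cF\to0,\\
0\to\tau\cA\to\cA\to\tau^{p-1}\cA\oplus\cF\to0,
\end{gather*}
in which the surjections are given by $\tau$, resp.\ $\tau^{p-1}$, and restriction.

Write $H^i$ for the cohomology of $h$. All these sheaves have $H^i=0$ for large $i$, and $H^i(\cA)=0$ for $i>0$. By descending induction $H^i$ vanishes on $\tau\cA$, $\tau^{p-1}\cA$ and $\cF$ for $i>0$. So both sequences stay exact after applying $H^0$. Since $\tau$ kills $H^0(\cA)$, this gives $H^0(\tau\cA)=H^0(\tau^{p-1}\cA)=0$, and then $H^0(\cA)\cong H^0(\cF)$.
\end{proof}

\subsection{Chains in a linear subset}

From here to the end of Section 4 we fix $\cC$ and $Z$ as in Theorem \ref{main}.

\begin{para}
For $x,z\in\cC$ and $w_1,\dots,w_r\in\tW$ let
$$C(w_1,\dots,w_r;x,z)=\{(x_0,\dots,x_r)\in\cC^{r+1}\mid x_0=x,\ x_r=z,\ \inv(x_{j-1},x_j)\le w_j\}.$$
For $x,z\in Z$ and dominant cocharacters $\xi^1,\dots,\xi^r$, define $C(\xi^1,\dots,\xi^r;x,z)\subset Z^{r+1}$ in the same way, using $\preceq$. We also allow a set $D$ of dominant cocharacters in place of some $\xi^j$. The condition is then $\inv(x_{j-1},x_j)\in D$.
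\end{para}

\begin{prop}\label{chains}
\begin{enumerate}
\item $C(w_1,\dots,w_r;x,z)$ is acyclic if $\inv(x,z)\le w_1*\dots*w_r$, and is empty otherwise.
\item The fibres of $\cC\to Z$ are acyclic.
\item $C(\xi^1,\dots,\xi^r;x,z)$ is acyclic if $\inv(x,z)\preceq\xi^1+\dots+\xi^r$, and is empty otherwise.
\item $Z\cap\Gr^c$ is acyclic for every $c\in\pi_1(G)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) For a pair $(w,\omega)$ with $\ell(\omega)=0$ this follows from (L1). Consider a pair $(w,s)$ with $s$ a simple reflection. Let $\Lambda$ be the line of type $s$ through $z$, and put $y=\pr_\Lambda(x)$ and $v=\inv(x,y)$. By (L2) we have $y\in\cC$. The condition $\inv(x,z)\le w*s$ is equivalent to $v\le w$. If it fails, there are no chains. If it holds, the space of chains is $\{y\}$ or $\Lambda\cap\cC$. By (L3) it is a point or a projective line, and so it is acyclic.

If (1) holds for $(w_1,w_2)$ and for $(w_1*w_2,w_3,\dots,w_r)$, then it holds for $(w_1,\dots,w_r)$, as one sees by forgetting $x_1$. Hence it holds for all sequences $(w,s_1,\dots,s_m,\omega)$. Now let $w'=s_1\cdots s_m\omega$ be a reduced expression. The forgetful map
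$$C(w,s_1,\dots,s_m,\omega;x,z)\to C(w,w';x,z)$$
has the acyclic fibres $C(s_1,\dots,s_m,\omega;x_1,z)$. So (1) holds for all pairs, and therefore in general.

(2) The fibre through $x\in\cC$ is $C(w_0,w_0;x,x)$.

(3) Lift $x,z$ to $\tilde x,\tilde z\in\cC$. By (2) the map from $C(w_{\xi^1},\dots,w_{\xi^r};\tilde x,\tilde z)$ to $C(\xi^1,\dots,\xi^r;x,z)$ has acyclic fibres. Now apply (1).

(4) Choose $x\in Z$. The sets $\{y\in Z\mid\inv(x,y)\preceq\xi\}$ with $[\xi]=c-w_G(x)$ are cofinal among the bounded closed subsets of $Z\cap\Gr^c$. Such a set is $C(\xi,-w_0\xi;x,x)$, which is acyclic by (3).
\end{proof}

\section{Negligible strata}

\subsection{Demazure powers}

\begin{lemma}\label{additive}
There is a constant $c_1$, depending only on the root system, such that $\ell(v*w)\ge\ell(v)+\ell(w)-c_1$ for all $v,w\in\tW$.
\end{lemma}

\begin{proof}
Passing to the factors of the adjoint group over $L$, we may assume that the root system is irreducible. Let $m$ exceed the length of every element of every proper standard parabolic subgroup of the affine Weyl group. Then any $m$ consecutive letters of a reduced word include all simple reflections.

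If $\ell(v)\le m\ell(w_0)$, it suffices to note that $\ell(v*w)\ge\ell(w)$. Otherwise write $v=v_1v_2$, where the lengths add and $v_2$ is a product of $m\ell(w_0)$ simple reflections. Then $v_2\ge w_0$, so $v*w\ge v_1*w_0*w$. Let $\lambda,\lambda'$ be dominant with $v_1\in W\epsilon^\lambda W$ and $w\in W\epsilon^{\lambda'}W$. Then $w_0*v_1*w_0*w*w_0=w_{\lambda+\lambda'}$, and therefore
$$\ell(v*w)\ge\ell(w_{\lambda+\lambda'})-2\ell(w_0)\ge\ell(v_1)+\ell(w)-3\ell(w_0).\qedhere$$
\end{proof}

\begin{para}\label{growth}
For $w\in\tW$ put
$$\gamma(w)=\lim_{n\to\infty}\frac1n\,\ell\bigl(w*\sigma(w)*\dots*\sigma^{n-1}(w)\bigr).$$
The limit exists by subadditivity, and $\ell(w)-c_1\le\gamma(w)\le\ell(w)$ by Lemma \ref{additive}. For a simple reflection $s$ we have $\gamma(s*v)=\gamma(v*\sigma(s))$, since the two $n$-fold products differ only by a letter at each end.
\end{para}

\subsection{Deligne-Lusztig reduction in a linear subset}

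For $w\in\tW$ and a set $D$ of dominant cocharacters we put
$$\cC_w=\{x\in\cC\mid\inv(x,\phi x)=w\},\qquad Z_D(\phi)=\{x\in Z\mid\inv(x,\phi x)\in D\}.$$
We write $Z_\lambda(\phi)$ and $Z_{\preceq\mu}(\phi)$ in the evident special cases.

\begin{lemma}\label{reduction}
Let $s$ be a simple reflection with $sw<w$, and put $w'=(sw)*\sigma(s)$. Then $\gamma(w)=\gamma(w')$, and $h(\cC_w)$ is isomorphic to a shift of $h(\cC_{w'})$.
\end{lemma}

\begin{proof}
Put $v=sw$ and $s'=\sigma(s)$. The first claim follows from \ref{growth}, as $w=s*v$.

For $x\in\cC_w$ there is a unique $y\in\Fl$ with $\inv(x,y)=s$ and $\inv(y,\phi x)=v$. It is the projection of $\phi x$ to a line through $x$, so it lies in $\cC$. Thus $x\mapsto(y,\phi x)$ identifies $\cC_w$ with
$$Y=\{(y,z)\in\cC^2\mid\inv(y,z)=v,\ \inv(z,\phi y)=s'\}.$$
We project to $y$, and write $\Lambda$ for the line of type $s'$ through $\phi y$.

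Suppose that $vs'>v$, so that $w'=vs'$. Then $y\in\cC_{w'}$ and $z=\pr_\Lambda(y)$. By (L2) every $y\in\cC_{w'}$ occurs, and $Y\cong\cC_{w'}$.

Suppose that $vs'<v$, so that $w'=v$. Then $y$ lies in $\cC_{vs'}$ or in $\cC_v$, and the fibre over such a $y$ is
$$(\Lambda\cap\cC)\setminus\{\pr_\Lambda(y),\phi y\}.$$
Over $\cC_{vs'}$ the two removed points coincide. The fibres are empty or affine lines by (L3), so this part of $Y$ is negligible. Over $\cC_v$ the two points are distinct, and $\Lambda\subset\cC$ by (L2) and (L3). This part of $Y$ is the complement of two disjoint sections in a $\mathbb P^1$-bundle over $\cC_v$. Hence $h(Y)\cong h(\cC_v)[-1]$.
\end{proof}

\begin{para}\label{henie}
We recall two results on $\tW$, which hold in equal and in mixed characteristic.

First, any $w$ can be transformed into an element of minimal length in its $\sigma$-conjugacy class by steps $w\mapsto sw\sigma(s)$ which do not increase the length \cite{HN1}. Second, suppose that $w$ has minimal length in its class and that $\inv(x,\phi x)=w$ for some $x\in\Fl$. Then $w$ has Newton point $\nu$, and $\ell(w)=\langle2\rho,\nu\rangle+\ell(u)$ for an element $u$ of a finite standard parabolic subgroup \cite[\S\S2--3]{He}.

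We also use Mazur's inequality: if $\inv(x,\phi x)=\lambda$ for some $x\in\Gr$, then $\nu_l\le\bar\lambda_l$ for all $l$ \cite{RR}.
\end{para}

\begin{prop}\label{strata}
There is a constant $c_2\geq 0$, depending only on the root system, with the following property. If $Z_\lambda(\phi)$ is not negligible, then $\sum_{l\in O}(\lambda_l-\nu_l)\le c_2$ for every $\sigma$-stable subset $O\subset\Delta$.
\end{prop}

\begin{proof}
By Proposition \ref{chains}(2) the preimage of $Z_\lambda(\phi)$ in $\cC$ is not negligible. So $\cC_w$ is not negligible for some $w\in W\epsilon^\lambda W$.

Suppose that $sw\sigma(s)\ne w$ has the same length as $w$. Then left multiplication by $s$ shortens one of these two elements, and Lemma \ref{reduction} relates it to the other. If instead $sw\sigma(s)$ is shorter than $w$, the lemma relates $w$ to the shorter element $sw$. By \ref{henie} and induction on the length, we reach an element $w'$ of minimal length in its class such that $\gamma(w')=\gamma(w)$ and $\cC_{w'}\neq\emptyset$. Then
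$$\langle2\rho,\lambda\rangle-\ell(w_0)\le\ell(w)\le\ell(w')+c_1=\langle2\rho,\nu\rangle+\ell(u)+c_1.$$
This bounds $\sum_{l\in\Delta}(\lambda_l-\nu_l)$. By Mazur's inequality the sum over $\Delta\setminus O$ is non-negative.
\end{proof}

\section{Connectedness}

\subsection{Reduction to the case where $\bar\mu-\nu$ is large}

In this subsection we deduce Theorem \ref{main} from the following proposition, whose proof takes up the rest of the section.

\begin{prop}\label{deep}
For every $a\ge0$ there is a constant $A$, depending only on $a$ and the root system, with the following property. Let $\mu$ be dominant, and suppose that there is a $\sigma$-invariant $\theta\in X_*(T)_\Q$ with
$$|\mu_l-\theta_l|\le a\quad\text{and}\quad\theta_l-\nu_l\ge A\qquad\text{for all }l\in\Delta.$$
Then $Z_{\preceq\mu}(\phi)\cap\Gr^c$ is acyclic for all $c\in\Pi(\mu,b)$.
\end{prop}

\begin{para}\label{periodic}
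By a \emph{lower set} we mean a finite set of dominant cocharacters which is closed under passing to smaller dominant cocharacters. Let $D$ be a difference of two lower sets, and let $n$ be a power of $p$. We denote by $Y_n(D)$ the set of sequences $(x_j)_{j\in\Z}$ in $Z$ such that
$$x_{j+n}=\phi^nx_j,\qquad\inv(x_j,x_{j+1})\in\sigma^jD\qquad\text{for all }j.$$
It is a locally closed subset of $\Gr^n$. The rule $(gx)_j=\phi^{-1}x_{j+1}$ defines an automorphism $g$ of the perfect ind-scheme $\Gr^n$, which preserves $Y_n(D)$ and satisfies $g^n=1$. The fixed points are the sequences $x_j=\phi^jx_0$. Thus
\begin{equation}\label{fix}
Y_n(D)^g=Z_D(\phi).
\end{equation}

Let $f:Y_n(D)\to Z$ be the map $x\mapsto x_0$. Its fibre over $x$ is
\begin{equation}\label{fibre}
C(D,\sigma D,\dots,\sigma^{n-1}D;x,\phi^nx),
\end{equation}
and its image lies in finitely many of the sets $Z_\lambda(\phi^n)$. Affine Deligne-Lusztig varieties have finite dimension \cite{He}, \cite{Zhu}. Hence so does $Y_n(D)$.
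\end{para}

\begin{proof}[Proof of Theorem \ref{main}]
For a power $N$ of $p$ put $\mu^{(N)}=\mu+\sigma(\mu)+\dots+\sigma^{N-1}(\mu)$. The difference $\mu^{(N)}-N\bar\mu$ is bounded independently of $N$. By Hodge-Newton irreducibility, all coordinates of $N\bar\mu-N\nu$ tend to infinity. So for large $N$, Proposition \ref{deep} applies to $\phi^N$ and $\mu^{(N)}$, with $\theta=N\bar\mu$.

Let $c\in\Pi(\mu,b)$. For $x\in\Gr^c$ and $j\geq 1$ we have
$$w_G(\phi^jx)=c+[\mu]+\dots+[\sigma^{j-1}\mu].$$
Taking $j=N$, we see that $c$ is one of the classes in the proposition. Hence $Z_{\preceq\mu^{(N)}}(\phi^N)\cap\Gr^c$ is acyclic.

Let $D$ be the set of dominant $\lambda\preceq\mu$, and let $Y=f^{-1}(\Gr^c)\subset Y_N(D)$. By Proposition \ref{chains}(3), $f$ maps $Y$ onto $Z_{\preceq\mu^{(N)}}(\phi^N)\cap\Gr^c$ with acyclic fibres. So $Y$ is acyclic. The displayed formula for $j=1$ shows that $g$ preserves $Y$. By Lemma \ref{smith} and \eqref{fix}, the set $Y^g=Z_{\preceq\mu}(\phi)\cap\Gr^c$ is acyclic.
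\end{proof}

\begin{cor}\label{fixed}
Suppose that $(\mu,b)$ is Hodge-Newton irreducible. Let $P$ be a pro-$p$ subgroup of the $\sigma$-centralizer $J_b(F)$ with $w_G(P)=0$. Then $\pi_0(X_{\preceq\mu}(b)^P)=\Pi(\mu,b)$.
\end{cor}

\begin{proof}
The group $P$ is bounded and is killed by $w_G$, so it lies in a parahoric subgroup of $G(L)$. In the reductive quotient of any such parahoric, its image is a finite $p$-group and so lies in a Borel subgroup. Hence $\Fl^P$ is non-empty and maps onto $\Gr^P$. It is closed and $\phi$-stable. Conditions (L1) and (L2) hold because the points in question are unique. Condition (L3) holds because a non-trivial element of $\mathrm{PGL}_2(\bar k)$ of $p$-power order has only one fixed point on $\mathbb P^1$.
\end{proof}

\subsection{Two lemmas on dominant cocharacters}

For any $\zeta\in X_*(T)$, dominant or not, let $S(\zeta)$ be the lower set of dominant $\eta\preceq\zeta$. In the rest of this section, the constants implied by $O(\cdot)$ depend only on $a$ and the root system. Estimates for cocharacters refer to their coordinates $\lambda_l$.

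\begin{lemma}\label{maximal}
Let $\mu$ be dominant and $\mu\preceq\zeta\preceq\mu+2\rho^\vee$. Then every maximal element of $S(\zeta)$ is $\mu+O(1)$. The same holds for every meet of maximal elements.
\end{lemma}

\begin{proof}
Let $\eta$ be maximal, and put $v=\mu-\eta$. The hyperplanes $\omega_l=0$ and $\alpha_l=0$ cut the real span of the coroots into finitely many rational cones. By Gordan's lemma, $v$ is a sum of non-zero elements of the coroot lattice which lie in the same closed cone as $v$, and which belong to a fixed finite set.

Let $u$ be one of the summands. The value of $\omega_l$ or $\alpha_l$ on $\eta+u$ lies between its values on $\eta$ and on $\mu$. Hence $\eta+u\in S(\zeta)$. By maximality, $u_l\le-1$ for some $l$. On the other hand $v_l\ge-(2\rho^\vee)_l$ for all $l$, and no two summands have $l$-th coordinates of opposite signs. So the number of summands is bounded. The claim about meets follows at once.
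\end{proof}

\begin{para}\label{step}
Let $\mu$ be dominant, and let $\theta$ be $\sigma$-invariant with $|\mu_l-\theta_l|\le a$ for all $l$. Fix $i\in\Delta$ and cocharacters $\zeta$ and $\zeta'=\zeta+\alpha_i^\vee$ with
$$\mu\preceq\zeta\preceq\zeta'\preceq\mu+2\rho^\vee.$$
Put
$$D=S(\zeta')\setminus S(\zeta)=\{\eta\in S(\zeta')\mid\eta_i=\zeta'_i\}.$$
Let $\Xi$ consist of the meets of non-empty sets of maximal elements of $S(\zeta)$, together with those for $S(\zeta')$. By Lemma \ref{maximal}, every element of $\Xi$ is $\theta+O(1)$.

On $\Gr\times\Gr$, consider the constant sheaf on the set $\{\inv\in D\}$, extended by zero. By Mayer-Vietoris it is obtained, by finitely many cones and shifts, from the constant sheaves on the closed sets $\{\inv\preceq\xi\}$ with $\xi\in\Xi$. This has the following consequence.
\begin{enumerate}
\item[$(*)$] Suppose that a space of chains is not negligible, and that one of its defining conditions is $\inv(x_j,x_{j+1})\in\sigma^jD$. Then for some $\xi\in\Xi$ it remains non-negligible when this condition is replaced by $\inv(x_j,x_{j+1})\preceq\sigma^j\xi$.
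\end{enumerate}
\end{para}

\begin{lemma}\label{support}
Let $n\ge|\Delta|$, let $x,z\in Z$, and put $\lambda=\inv(x,z)$. Suppose that $C(D,\sigma D,\dots,\sigma^{n-1}D;x,z)$ is not negligible. Then
$$\lambda_{i'}\ge n\theta_{i'}-O(n)$$
for every $i'$ in the $\sigma$-orbit of $i$.
\end{lemma}

\begin{proof}
Write $i'=\sigma^j(i)$ with $0\le j<n$. Apply $(*)$ to every step of the chain except the one with the condition $\sigma^jD$. Let $\xi$ be the sum of the $n-1$ bounds obtained in this way. Then $\xi=(n-1)\theta+O(n)$.

For dominant $\eta$, let $C_\eta$ be the space of chains with these $n-1$ bounds, and with the bound $\eta$ at the remaining step. By Proposition \ref{chains}(3), $C_\eta$ is acyclic if $\eta\succeq\lambda-\xi$, and is empty otherwise. This condition on $\eta$ is stable under meets, and $C_\eta\cap C_{\eta'}=C_{\eta\wedge\eta'}$. So for any lower set $S$, the union $C_S=\bigcup_{\eta\in S}C_\eta$ is acyclic or empty, by Mayer-Vietoris.

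By construction $C_{S(\sigma^j\zeta')}\setminus C_{S(\sigma^j\zeta)}$ is not negligible. Hence the first of these two spaces is non-empty, and the second is empty. Let $\eta$ be the least element of $S(\sigma^j\zeta')$ with $\eta\succeq\lambda-\xi$. Then $\eta\in\sigma^jD$. Put
$$d=\sigma^j\zeta'-\eta,\qquad e=\eta+\xi-\lambda.$$
Both have non-negative coordinates, and $d_{i'}=0$. Thus $\lambda_{i'}=n\theta_{i'}-e_{i'}+O(n)$, and it remains to show that $e_{i'}=O(n)$.

We may assume that $e_{i'}>0$. Let $H$ be the connected component of $i'$ in the subdiagram $\{l\mid e_l>0\}$ of the Dynkin diagram. For $l\in H$ the cocharacter $\eta-\alpha_l^\vee$ is not dominant, by the minimality of $\eta$. Therefore
$$0\le\langle\alpha_l,\eta\rangle\le1\qquad(l\in H).$$
Since $\sigma^j\zeta'$ is within $O(1)$ of a dominant cocharacter, this gives
$$-O(1)\le\langle\alpha_l,d\rangle\le2d_l-\sum_{m\text{ adjacent to }l}d_m\qquad(l\in H).$$
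Starting from $d_{i'}=0$ and moving along $H$, we find that $d_l=O(1)$ for $l\in H$. The same inequalities then give $\langle\alpha_l,d\rangle=O(1)$, and hence $\langle\alpha_l,\theta\rangle=O(1)$, for $l\in H$. As $\lambda$ is dominant, we obtain
$$\sum_{m\in H}\langle\alpha_l,\alpha_m^\vee\rangle e_m=\langle\alpha_l,e\rangle\le\langle\alpha_l,\eta+\xi\rangle=O(n)\qquad(l\in H).$$
The inverse of the Cartan matrix of $H$ has non-negative entries. Hence $e_{i'}=O(n)$.
\end{proof}

\subsection{Proof of Proposition \ref{deep}}

\begin{para}
Keep the notation of \ref{step}, and assume that $\theta_l-\nu_l\ge A$ for all $l$. We first show that $Z_D(\phi)$ is negligible if $A$ is large enough. Let $n\ge|\Delta|$ be a power of $p$. By Lemma \ref{smith} and \eqref{fix}, it suffices to show that $Y_n(D)$ is negligible. This space is stratified by finitely many sets $f^{-1}(Z_\lambda(\phi^n))$. Suppose that one of them is not negligible.

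Apply $(*)$ to all $n$ steps. We obtain a non-negligible space over $Z_\lambda(\phi^n)$ which, by Proposition \ref{chains}(3), is proper with acyclic fibres. So $Z_\lambda(\phi^n)$ is not negligible. Let $O_i$ be the $\sigma$-orbit of $i$. Proposition \ref{strata}, applied to $\phi^n$, gives
$$\sum_{l\in O_i}(\lambda_l-n\nu_l)\le c_2.$$
On the other hand, some fibre \eqref{fibre} over $Z_\lambda(\phi^n)$ is not negligible. By Lemma \ref{support} there is a constant $c_3$, depending only on $a$ and the root system, such that
$$\lambda_l-n\nu_l\ge n(A-c_3)\qquad(l\in O_i).$$
For $A=c_2+c_3+1$ these two statements contradict each other.
\end{para}

\begin{para}
Passing from $\mu$ to $\mu+2\rho^\vee$ by one simple coroot at a time, we conclude that the restriction map
$$h(Z_{\preceq\mu+2\rho^\vee}(\phi))\to h(Z_{\preceq\mu}(\phi))$$
is an isomorphism. The hypotheses of the proposition are preserved when $2\rho^\vee$ is added to both $\mu$ and $\theta$. So the same holds with $\mu+2r\rho^\vee$ in place of $\mu+2\rho^\vee$, for every $r\ge0$.

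The union of the sets $Z_{\preceq\mu+2r\rho^\vee}(\phi)$ is $\coprod_{c\in\Pi(\mu,b)}Z\cap\Gr^c$, and each bounded subset of the union lies in one of them. Passing to the limit over $r$, and separating the components of $\Gr$, we get
$$h(Z\cap\Gr^c)\cong h(Z_{\preceq\mu}(\phi)\cap\Gr^c)\qquad(c\in\Pi(\mu,b)).$$
The left side is $\Fp$ by Proposition \ref{chains}(4). This proves Proposition \ref{deep}. \qed
\end{para}

\section{Application to Rapoport-Zink spaces}

\subsection{Orders of endomorphisms}

\begin{para}\label{rzsetup}
Let $F=\Q_p$, and let $(G,b,\mu)$ and $R$ be as in Theorem \ref{orders}. Then $R=\cO_{F_1}+\fn$, where the radical $\fn$ has a power contained in $pR$.

The isocrystal of $\mathbb X$ decomposes as $N=\bigoplus_\tau N_\tau$, according to the embeddings $\tau:F_1\to L$. The points of $\Gr$ are the lattices $M=\bigoplus M_\tau$, which in the PEL case must be self-dual up to a scalar. Dieudonn\'e theory identifies the perfection of $\cM_{\mathrm{red}}$ with $X_{\preceq\mu}(b)$, see \cite[\S5]{CKV} and \cite[\S3]{Zhu}. The points of $\cM^R$ correspond to the $R$-stable lattices.

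A point of $\Fl$ gives a complete periodic lattice chain in each $N_\tau$. In the symplectic case each chain is self-dual, and in the unitary case the chains for conjugate embeddings are dual to each other. Let $\cC\subset\Fl$ be the set of points for which all lattices of all chains are $R$-stable. It is closed, and $\phi(\cC)=\cC$ since $R$ commutes with the Frobenius of $N$.
\end{para}

\begin{prop}\label{linear}
The set $\cC$ is linear, and its image in $\Gr$ is the set of $R$-stable lattices.
\end{prop}

\begin{proof}
Note that the dual of an $R$-stable lattice is $R$-stable, because $R$ is stable under the Rosati involution.

We first show that $\Gr$ contains an $R$-stable lattice. This is clear in the EL case. In the unitary case, choose a stable $M_\tau$ for one embedding in each conjugate pair, and take its dual for the other. In the symplectic case, let $M$ be maximal among the $R$-stable lattices with $M\subset M^\vee$. If $M\ne M^\vee$, then $M^\vee/M$ contains a simple $R\otimes\cO_L$-module. This module has length one over $\cO_L$, by the assumption on the residue field of $R$. Its preimage is again contained in its dual, since the form is alternating. This contradicts maximality.

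Next let $M\in\Gr$ be $R$-stable. The ideal $\fn$ acts nilpotently on each $M_\tau/pM_\tau$, so it preserves a complete flag. In the unitary case we choose dual flags for conjugate embeddings. In the symplectic case we obtain a self-dual flag by choosing a line $J$ killed by $\fn$ and continuing in $J^\perp/J$. Thus $M$ lifts to $\cC$. This proves the second assertion, and that $\cC\neq\emptyset$.

Condition (L1) holds because points in relative position of length $0$ give the same chains, up to numbering. A line $\Lambda$ has the following form. For some $\tau$ there are lattices $M'\subset M''$ in $N_\tau$, with $M''/M'\cong\bar k^2$, which belong to all chains on $\Lambda$. The points of $\Lambda$ correspond to the lattices $Q$ strictly between them, and only $Q$, its scalar multiples and their duals vary along $\Lambda$.

Suppose that $\Lambda$ meets $\cC$. Then $M'$ and $M''$ are $R$-stable, and $Q$ defines a point of $\cC$ if and only if it is $R$-stable. Since $\fn$ acts nilpotently on $M''/M'$, it preserves either all lines of this plane or exactly one. This proves (L3).

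Finally let $x\in\cC$. Let $M_x$ be the smallest lattice in the chain of $x$ in $N_\tau$ such that $M_x\cap M''\not\subset M'$, and put $Q=M'+(M_x\cap M'')$. Then $Q/M'$ is a line, and $Q$ is $R$-stable. The common stabilizer of $x$ and $\Lambda$ in $G(L)$ fixes $Q$. This stabilizer contains a root subgroup acting transitively on $\Lambda\setminus\{\pr_\Lambda(x)\}$. So $Q$ corresponds to $\pr_\Lambda(x)$, which proves (L2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{orders}]
By \cite{CKV}, or by Theorem \ref{main} for $\cC=\Fl$, the connected components of $\cM$ are its parts lying over the elements of $\Pi(\mu,b)$. Now apply Theorem \ref{main} to the set $\cC$ of Proposition \ref{linear}.
\end{proof}

\subsection{Kudla-Rapoport cycles}

\begin{para}\label{krsetup}
Let $E/\Q_p$ be the unramified quadratic extension. Take the unitary datum with $F_1=E$, signature $(r,s)$ with $r,s>0$, and $b$ basic. As $\mu$ is not central, $(\mu,b)$ is Hodge-Newton irreducible. We choose $\mathbb X$ principally polarized and of signature $(r,s)$, and we write $N=N_0\oplus N_1$.

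Let $\cN\subset\cM$ be the open and closed part whose points are the self-dual lattices $M=M_0\oplus M_1$. Self-duality fixes the sum of the volumes of $M_0$ and $M_1$, and the signature fixes their difference. So $\cN$ lies over a single element of $\Pi(\mu,b)$, and is a connected component of $\cM$.

Let $\mathbb Y$ be a supersingular $p$-divisible group of height $2$, with an action of $\cO_E$ and a principal polarization inducing conjugation on $\cO_E$. For $x\in\Hom^0_E(\mathbb Y,\mathbb X)$ let $x^\dagger$ be the adjoint. Then $x^\dagger y\in\End^0_E(\mathbb Y)=E$ for any two such $x,y$. Following \cite{KR}, $\cZ(x_1,\dots,x_m)\subset\cN$ is the locus where the $x_i$ extend to homomorphisms from the canonical lift of $\mathbb Y$. Its $\bar k$-points are the lattices containing the image of the Dieudonn\'e module of $\mathbb Y$ under each $x_i$.
\end{para}

\begin{proof}[Proof of Theorem \ref{kr}]
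Put $\fn=p\cO_E+\sum_{i,j}\cO_E\,x_ix_j^\dagger$ and $R=\cO_E+\fn$. By hypothesis $\fn^2\subset p\fn$. So $R$ is a local order with the same residue field as $E$. By Theorem \ref{orders}, it suffices to show that $\cZ(x_1,\dots,x_m)$ and $\cN\cap\cM^R$ have the same $\bar k$-points. The first is clearly contained in the second.

Conversely, let $M\in\cN(\bar k)$ be stable under $xx^\dagger$, where $x\ne0$ is one of the $x_i$. Let $\Phi$ denote Frobenius. After exchanging the indices $0$ and $1$ if necessary, the Dieudonn\'e module of $\mathbb Y$ has a homogeneous basis $e_0,e_1$ with $\Phi e_0=e_1$ and $\Phi e_1\in p\cO_L^\times e_0$. Let $a_j$ be the largest integer with $x(e_j)\in p^{a_j}M_j$. Since $\Phi M\subset M$, we have $a_0\le a_1\le a_0+1$.

Up to a unit, $xx^\dagger$ acts on $N_0$ by $v\mapsto\langle v,x(e_1)\rangle x(e_0)$. The pairing between $M_0$ and $M_1$ is perfect, so the stability of $M_0$ means that $a_0+a_1\ge0$. Hence $a_0,a_1\ge0$, as required.
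\end{proof}

\subsection{Arbitrary orders}

\begin{ex}\label{quiver}
The conclusion of Theorem \ref{orders} fails badly without a condition on $R$. Take the EL datum with $F_1=E$ and $\mathbb X$ supersingular of signature $(r,n-r)$, where $0<r<n$. Then $\End^0_E(\mathbb X)=M_n(E)$. We identify $N_0$ with $L^n$ so that $\tau=p^{-1}\Phi^2$ acts as $\sigma^2$ on coordinates. Put $Q=M_0$ and $Q'=\Phi M_1$. The points of $\cM$ are then the pairs of lattices in $L^n$ with
$$pQ\subset Q'\subset Q,\qquad p\tau Q\subset Q'\subset\tau Q,\qquad\dim Q/Q'=r.$$

Let $\bar R\subset M_n(\mathbb F_{p^2})$ be a subalgebra, and let $R$ be its preimage in $M_n(\cO_E)$. Since $R\supset pM_n(\cO_E)$, every $R$-stable lattice lies between $p^{j+1}\cO_L^n$ and $p^j\cO_L^n$ for some $j$. On the component of $\cM$ where $Q$ has the volume of $\cO_L^n$, this forces $Q=\cO_L^n$. So this part of $\cM^R$ is, up to perfection, the variety of $\bar R$-submodules of codimension $r$ in $\bar k^n$.

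If $\bar R$ is the image of a path algebra, this variety is a disjoint union of quiver Grassmannians. By Reineke's construction \cite{Re}, every projective scheme over $\Fp$ occurs among these, up to perfection.
\end{ex}

\end{document}
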